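\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Leb}{\mathcal{L}^n}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fe}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lip}{Lip_1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
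\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\slope}{sl}

\title{Non-differentiability sets of typical\\ and of individual Lipschitz maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
We show that the typical $1$-Lipschitz map $[0,1]^n\to\R^m$ is differentiable along no $k$-plane at any point of a set $E$ exactly when $E$ is covered by countably many closed sets with a tangent field of dimension $\min\{k,m\}-1$. The dimensions and the set are arbitrary. We also show that, for $m\ge n$, the non-differentiability sets of Lipschitz maps $\R^n\to\R^m$ are precisely the Lebesgue-null $G_{\delta\sigma}$ sets.

\section{Introduction}

On the real line, the sets where a Lipschitz function can fail to be differentiable were determined in \cite{Z}:

\begin{theorem}[Zahorski]\label{t:Z}
A subset of $\R$ is the set of non-differentiability points of a Lipschitz function $\R\to\R$ if and only if it is a Lebesgue-null $G_{\delta\sigma}$ set.
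\end{theorem}

Typical functions, in the sense of Baire category, behave better. Preiss and Ti\v{s}er \cite{PT} proved that the typical $1$-Lipschitz function is nowhere differentiable on an analytic set exactly when that set lies in a null $F_\sigma$ set. The following higher-dimensional version is the main result of \cite{Me}.

\begin{theorem}[Merlo]\label{t:M}
Let $m\ge n$ and let $E\Subset(0,1)^n$ be analytic. The typical map in $\lip([0,1]^n,\R^m)$ has no directional derivative at any point of $E$ if and only if countably many closed purely unrectifiable sets cover $E$.
\end{theorem}

Dymond and Maleva \cite{DM1} proved that the same condition decides whether the typical \emph{real-valued} function has a point of differentiability in an analytic set. Neither theorem says when a vector-valued map has more than one directional derivative at a point.

The answer involves the tangent fields of Alberti, Cs\"ornyei and Preiss. A set has a $d$-dimensional tangent field if one can attach to each of its points a subspace of dimension at most $d$, so that every Lipschitz curve is tangent to these subspaces almost everywhere on the set (Definition \ref{d:tf}).

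\begin{theorem}\label{t:A}
Let $n,m\ge1$, let $1\le k\le n$, and let $E\subseteq(0,1)^n$ be any set. The following are equivalent:
\begin{itemize}
\item[(i)] $E$ is covered by countably many closed sets, each with a tangent field of dimension $\min\{k,m\}-1$;
\item[(ii)] the typical $f\in\lip([0,1]^n,\R^m)$ is differentiable along no $k$-plane at any point of $E$.
\end{itemize}
In particular, for $m\ge n$ the typical map is nowhere differentiable on $E$ if and only if $E$ is contained in a Lebesgue-null $F_\sigma$ set.
\end{theorem}

The case $k=1$ is Theorem \ref{t:M}, without the restriction $m\ge n$ and without analyticity. The case $k=n$ settles ordinary differentiability for every pair of dimensions. If $E$ is analytic and (i) fails, we also show that the typical map \emph{is} differentiable along a $k$-plane somewhere in $E$. For $k=1$ we allow arbitrary norms and many infinite-dimensional targets (Theorem \ref{t:norms}).

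Thus, for $m\ge n$, Baire category reaches the subsets of null $F_\sigma$ sets and no others. The same perturbations, used in a direct construction, reach all null sets, and in fact give Theorem \ref{t:Z} in every dimension.

\begin{theorem}\label{t:B}
Let $m\ge n\ge1$. A subset of $\R^n$ is the set of non-differentiability points of a Lipschitz map $\R^n\to\R^m$ if and only if it is a Lebesgue-null $G_{\delta\sigma}$ set.
\end{theorem}

The range is optimal: for $m<n$, some null set contains a point of differentiability of every Lipschitz map $\R^n\to\R^m$ \cite{P,PS}. We do not describe the non-differentiability sets of individual maps when $m<n$.

\subsection*{Scheme of the proof}

Both theorems use smooth maps $\varphi:\R^n\to\R^n$ which, up to small errors, satisfy:
\begin{itemize}
\item[($\alpha$)] $\varphi$ is uniformly small, $D\varphi$ is symmetric, and $0\le D\varphi\le I$;
\item[($\beta$)] $\dv\varphi\ge n-d$ on a given compact set $K$.
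\end{itemize}
These conditions are convex and single out no direction. A separation argument and a martingale argument show that such maps exist exactly when $K$ has a $d$-dimensional tangent field.

If $g$ is a smooth contraction, then on $K$ the derivative of $g-Dg\,\varphi$ has at most $d$ singular values close to $1$. This leaves room to add an oscillation along any $(d+1)$-plane, which proves (i)$\Rightarrow$(ii).

For the converse we start from a residual set $\mathcal R$ of maps and a point $x$, and try to build a member of $\mathcal R$ whose derivative at $x$ is isometric on a plane. The construction can be blocked only by one of countably many compact sets. If it is blocked for every plane, then $x$ lies in a finite intersection of these sets which has a tangent field of lower dimension. The argument treats one point at a time, so it needs no regularity of $E$.

For Theorem \ref{t:B} we combine maps satisfying ($\alpha$) and ($\beta$) into everywhere differentiable maps $\psi_j$ whose divergence is bounded below near a given null set. We then iterate $f_{j+1}=f_j-A_j\psi_j$. The matrix $A_j$ is an explicit polynomial in $Df_j$, chosen so that $Df_j$ stays in the unit ball but cannot converge on the set.

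\subsection*{Related results}

Alberti, Cs\"ornyei and Preiss \cite{ACP1,ACP2} announced a description of the subsets of non-differentiability sets through tangent fields, and that every planar null set is such a subset. Cs\"ornyei and Jones announced the latter statement in all dimensions (see \cite{PS}); we know of no published proof. Theorem \ref{t:B} implies that statement and, in addition, prescribes the set exactly. The corresponding questions for measures were solved in \cite{AM,DR}.

G\'asp\'ar \cite{G} recently solved Laczkovich's problem through a covering theorem for sets of small measure, proved with proximal maps and Brouwer's theorem. His theorem implies a sharper form of our Lemma \ref{l:transport}, so that lemma is not new. We include a proof by optimal transport to keep the paper self-contained.

Dymond and Maleva \cite{DM2} extended the non-differentiability half of Theorem \ref{t:M} to all norms and Banach targets. Bate \cite{B} and Tak\'a\v{c} \cite{T} used tangent fields to study the size of typical Lipschitz images.

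Two ideas come from the earlier proofs. The perturbation $g-Dg\,\varphi$ is from \cite{Me}. The stability of nearly isometric derivatives, combined with a maximal inequality, is from \cite{PT,Me}. Other borrowed ideas are credited where they are used.

\subsection*{Structure of the paper}

Section \ref{s:prel} constructs the maps $\varphi$. Section \ref{s:main} states the results in full and reduces them to three propositions. These are proved in Sections \ref{s:rough}, \ref{s:point} and \ref{s:zah}, which are independent of each other.

\section*{Notation}

\begin{tabular}{p{2.6cm}p{0.74\textwidth}}
$|\cdot|$, $\|\cdot\|$ & Euclidean norm and operator norm; distances between matrices are taken in the operator norm,\\
$B_r(x)$, $B_r$ & open balls of radius $r$ centred at $x$ and at $0$,\\
$Q$ & the cube $[0,1]^n$,\\
$\lip(Q,Y)$ & $1$-Lipschitz maps $Q\to Y$, with the supremum distance,\\
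$O(k,n)$ & linear isometries $\R^k\to\R^n$,\\
$\cP$ & symmetric $n\times n$ matrices $P$ with $0\le P\le I$,\\
$\cP(t)$ & the compact convex set $\{P\in\cP:\tr P\ge t\}$,\\
$\Leb$ & Lebesgue measure.
\end{tabular}

\medskip
A $k$-plane is a $k$-dimensional linear subspace. A map $f$ is \emph{differentiable at $x$ along} a plane $W$ if $f(x+w)=f(x)+Aw+o(|w|)$ for $w\in W$, with $A$ linear. A property is \emph{typical} if it holds on a residual set. Mollifiers are non-negative and compactly supported.

\section{Preliminary results}\label{s:prel}

\subsection{Small maps with large divergence}

We use two classical facts.
\begin{itemize}
\item[(M)] (Moreau \cite{Mo}.) Let $v:\R^n\to\R$ be convex and $r$-Lipschitz. Every $x$ has a unique decomposition $x=J_v(x)+\varphi_v(x)$ with $\varphi_v(x)\in\partial v(J_v(x))$. Both $J_v$ and $\varphi_v$ are $1$-Lipschitz gradients of convex functions. Hence $|\varphi_v|\le r$, $D\varphi_v\in\cP$ a.e., and $J_v(y+\nabla v(y))=y$ wherever $\nabla v(y)$ exists.
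\item[(B)] (Brenier and McCann, see \cite{Mc}.) Let $\sigma>0$ be a function on $\R^n$ with integral $\Leb(B_r)$. There is a convex $u:\R^n\to\R$, unique up to a constant, whose gradient pushes $\sigma\Leb$ forward to Lebesgue measure on $B_r$. In particular $u$ is $r$-Lipschitz.
\end{itemize}

\begin{lemma}\label{l:transport}
Let $0<t<1$ and $\Lambda:=(t/(1-t))^n$. Let $K$ be compact with $\Lambda\Leb(K)<\Leb(B_r)$. There is a smooth $\varphi:\R^n\to\R^n$ with $|\varphi|\le r$ and $D\varphi\in\cP$ everywhere, and $\dv\varphi\ge t$ on $K$.
\end{lemma}

\begin{proof}
Choose a non-negative $\rho\in C_c(\R^n)$ which equals $\Lambda$ on an open set $U\supseteq K$ and satisfies $\int\rho<\Leb(B_r)$. Let $\mathcal V$ be the set of convex $r$-Lipschitz functions on $\R^n$ vanishing at $0$. It is convex, and compact for locally uniform convergence.

For $v\in\mathcal V$ and a Borel set $A$, the set $\{y:y+\nabla v(y)\in A\}$ lies in $J_v(A)$, so its measure is at most $\Leb(A)$. Thus $\int\rho(y+\nabla v(y))\,dy\le\int\rho$, and there is a unique $c_v>0$ such that
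\[
\sigma_v(y):=\rho(y+\nabla v(y))+c_ve^{-|y|^2}
\]
has integral $\Leb(B_r)$. Let $\Psi(v)\in\mathcal V$ be the function given by (B) for $\sigma_v$.

The map $\Psi$ is continuous. Indeed, if $v_i\to v$, then $\nabla v_i\to\nabla v$ a.e. by convexity, and so $\sigma_{v_i}\to\sigma_v$ in $L^1$. If a subsequence of $\Psi(v_i)$ converges to $u$, the gradients again converge a.e. Hence $\nabla u$ pushes $\sigma_v\Leb$ to Lebesgue measure on $B_r$, and $u=\Psi(v)$.

By the Schauder--Tychonoff theorem, $\Psi$ has a fixed point $v$. Write $J=J_v$ and $\varphi=\varphi_v$. We claim that $\|D\varphi\|\ge t$ a.e. in $U$. Otherwise there is a set $A\subseteq U$ of positive measure on which
\[
0\le\det D\varphi<t^n,\qquad \det DJ>(1-t)^n.
\]
By the area formula, $J$ sends only a null part of $A$ into the non-differentiability set of $v$. We discard that part and pass to a compact subset of positive measure. For $x\in A$ and $y=J(x)$ we now have $\nabla v(y)=\varphi(x)$ and $y+\nabla v(y)=x$. So $J$ is injective on $A$, $\sigma_v\ge\Lambda$ on $J(A)$, and $\nabla v$ maps $J(A)$ into $\varphi(A)$. Since $\Psi(v)=v$,
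\[
t^n\Leb(A)<\Lambda\Leb(J(A))\le\int_{J(A)}\sigma_v\le\Leb(\varphi(A))<t^n\Leb(A),
\]
which is absurd. Therefore $\dv\varphi\ge\|D\varphi\|\ge t$ a.e. in $U$, and a fine mollification of $\varphi$ has the required properties.
\end{proof}

\subsection{Tangent fields of compact sets}

\begin{definition}\label{d:tf}
A Borel set $F\subseteq\R^n$ has a \emph{$d$-dimensional tangent field} if there are subspaces $V(x)$, $x\in F$, of dimension at most $d$, such that $\{(x,v):x\in F,\ v\in V(x)\}$ is Borel and every Lipschitz curve $\gamma:[0,1]\to\R^n$ satisfies
\[
\gamma'(t)\in V(\gamma(t))\qquad\text{for a.e. }t\in\gamma^{-1}(F).
\]
\end{definition}

A finite vector- or matrix-valued measure $T$ is \emph{normal} if its divergence, taken row by row, is a finite measure. We write $T=\theta|T|$ for its polar decomposition.

Smirnov's theorem \cite{S} states that a normal $\R^n$-valued measure is a superposition of Lipschitz curves without cancellation of mass. We use the following consequence. If $A$ is Borel and $|T|(A)>0$, there is a Lipschitz curve $\gamma$ such that, for a set of $t$ of positive measure, $\gamma(t)\in A$ and $\gamma'(t)$ is a non-zero multiple of $\theta(\gamma(t))$.

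\begin{proposition}\label{p:tf}
Let $K\subseteq\R^n$ be compact and $0\le d<n$. The following are equivalent:
\begin{itemize}
\item[(a)] $K$ has a $d$-dimensional tangent field;
\item[(b)] every normal measure $T=\theta|T|$ with values in $n\times n$ matrices satisfies $\operatorname{rank}\theta\le d$ at $|T|$-a.e. point of $K$;
\item[(c)] for every $\eps>0$ there is $\varphi\in C_c^\infty(\R^n,\R^n)$ with $|\varphi|\le\eps$ and $\dist(D\varphi,\cP)\le\eps$ on $\R^n$, and $\dist(D\varphi,\cP(n-d))\le\eps$ on $K$.
\end{itemize}
\end{proposition}

\begin{proof}
(a)$\Rightarrow$(b). Let $\theta_l$ be the $l$-th row of $\theta$. By Smirnov's theorem for the $l$-th row of $T$, the set $\{x\in K:\theta_l(x)\notin V(x)\}$ is $|T|$-null.

\smallskip
(b)$\Rightarrow$(c). In the Banach space $C_0(\R^n,\R^n\times\R^{n\times n})$ consider the subspace $\Gamma:=\{(\varphi,D\varphi):\varphi\in C_c^\infty\}$ and the non-empty convex set
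\[
\mathcal C:=\{(0,A):A(\R^n)\subseteq\cP,\ A(K)\subseteq\cP(n-d)\}.
\]
If (c) fails, they have positive distance. The Hahn--Banach theorem then gives a pair of finite measures $(\nu,T)$ which vanishes on $\Gamma$ and is at least $1$ on $\mathcal C$. The first property says that $\dv T=\nu$, so $T$ is normal.

Let $P(x)$ be the orthogonal projection onto $\ker\theta(x)$ for $x\in K$, and let $P=0$ off $K$. Then $\int P:dT=0$. By (b), $P\in\cP(n-d)$ at $|T|$-a.e. point of $K$.

By the theorems of Lusin and Tietze, followed by a retraction onto $\cP(n-d)$, there are continuous maps $P_i:\R^n\to\cP(n-d)$ with $\int_K\|P_i-P\|\,d|T|\to0$. Put $A_i:=(1-i\dist(\cdot,K))_+P_i$. Then $(0,A_i)\in\mathcal C$ and $A_i\to P$ in $L^1(|T|)$. This gives the contradiction $1\le\int A_i:dT\to0$.

\smallskip
(c)$\Rightarrow$(a). We choose integer powers of two $1=s_1>s_2>\cdots$ and maps $\varphi_j$ inductively. Take $\varphi_j$ from (c) with $\eps=2^{-j}s_j$. Then take $s_{j+1}$ so small that $D\varphi_j$ oscillates by at most $2^{-j}$ on sets of diameter $s_{j+1}$. For $x\in K$ define
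\[
V(x):=\{v\in\R^n:D\varphi_j(x)v\to0\}.
\]
This family has Borel graph. Any cluster point of $D\varphi_j(x)$ lies in $\cP(n-d)$, so it has rank at least $n-d$, and it vanishes on $V(x)$. Hence $\dim V(x)\le d$.

Let $\gamma$ be a Lipschitz curve. After splitting and reparametrising, we may assume that it is $1$-Lipschitz. Let $M_j:=D\varphi_j\circ\gamma$, and let $v_j$ be obtained by averaging $\gamma'$ over the dyadic intervals of length $s_j$. Then
\[
\Big|\int_0^1\langle M_j\gamma',v_j\rangle\Big|\le2^{1-j},\qquad
\Big|\int_0^1\langle M_j(\gamma'-v_{j+1}),v_j\rangle\Big|\le2^{1-j}.
\]
For the first bound, integrate $M_j\gamma'=(\varphi_j\circ\gamma)'$ over each interval of length $s_j$. For the second, note that on each interval of length $s_{j+1}$ the function $\gamma'-v_{j+1}$ has mean zero, $v_j$ is constant, and $M_j$ oscillates by at most $2^{-j}$.

For $P\in\cP$ we have
\[
|Pv|^2\le\langle Pv,v\rangle+\langle Pw,w\rangle\le2\langle Pw,v\rangle+|w-v|^2.
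\]
If $|v|,|w|\le1$ and $P$ is replaced by $M_j(t)$, the inequality between the outer terms holds with an error of at most $5\cdot2^{-j}$. Therefore
\[
\int_0^1|M_jv_j|^2\le13\cdot2^{-j}+\int_0^1|v_{j+1}-v_j|^2.
\]
The differences $v_{j+1}-v_j$ are orthogonal in $L^2$, so the right side is summable. Thus $M_jv_j\to0$ a.e. Since $v_j\to\gamma'$ a.e., we obtain $M_j\gamma'\to0$ a.e., as required.
\end{proof}

\begin{corollary}\label{c:ends}
A compact set $K\subseteq\R^n$ has a $0$-dimensional tangent field if and only if it is purely unrectifiable. It has an $(n-1)$-dimensional tangent field if and only if $\Leb(K)=0$.
\end{corollary}

\begin{proof}
The first claim is the area formula for curves. For the second, let $\chi$ be a smooth compactly supported cut-off equal to $1$ near $K$. If $\Leb(K)>0$, then $T=\chi I\Leb$ violates (b). If $\Leb(K)=0$, take $\varphi$ from Lemma \ref{l:transport} with $r$ small and $t$ close to $1$. Then $\chi\varphi$ satisfies (c), because every element of $\cP(t)$ is within $1-t$ of $\cP(1)$.
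\end{proof}

That null sets satisfy (b) with $d=n-1$ is a theorem of De Philippis and Rindler \cite{DR}.

\subsection{Smooth contractions and extremal linear maps}\label{ss:norms}

Let $X$ be $\R^n$ with an arbitrary norm, and let $Y\neq\{0\}$ be a separable Banach space. For Theorem \ref{t:A} only Euclidean $X$ and $Y$ are needed. Multiplying both norms by a constant, we assume $\|\cdot\|_X\le|\cdot|$. We write $|\cdot|$ also for the norm of $Y$. Operator norms $\|\cdot\|$ always refer to the Euclidean norm on the domain.

Let $\cK$ be the set of linear maps $X\to Y$ with Lipschitz constant at most $1$, and define $\lip(Q,Y)$ using the norm of $X$. All these maps are also $1$-Lipschitz for the Euclidean distance.

Let $\cS$ be the set of smooth $g:Q\to Y$ with $Dg(Q)\subseteq\operatorname{int}\cK$. It is dense in $\lip(Q,Y)$: precompose with a slight contraction towards the centre of $Q$, then mollify. We fix a countable set $\cD\subseteq\cS$ which is dense in $\cS$ for the $C^1$ norm.

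\begin{definition}
Let $\fe\in O(k,n)$. A map $L\in\cK$ is \emph{$\fe$-extremal} if for every $\alpha>0$ there is a continuous linear functional $\ell$ on the space of linear maps $\R^k\to Y$ such that
\begin{equation}\label{e:extremal}
\|(L-M)\fe\|\le\alpha+\ell\big((L-M)\fe\big)\qquad\text{for all }M\in\cK.
\end{equation}
\end{definition}

\begin{lemma}\label{l:extremal}
\begin{itemize}
\item[(a)] If $X$ and $Y$ are Euclidean, $L\in\cK$ and $L\fe$ is an isometry, then $L$ is $\fe$-extremal.
\item[(b)] Let $k=1$, so that $\fe$ is a unit vector $e$. If $y_0$ is a strongly exposed point of the closed unit ball of $Y$, there is an $\fe$-extremal $L$ with $Le=\|e\|_Xy_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The Hilbert--Schmidt norm $s$ of $(L-M)\fe$ satisfies $s^2\le2\langle L\fe,(L-M)\fe\rangle$. Now use $s\le\alpha+s^2/(4\alpha)$.

(b) By the Hahn--Banach theorem, some $L\in\cK$ of rank one has $Le=\|e\|_Xy_0$. Let $y^*$ strongly expose $y_0$. For $|y|\le1$ we have $y^*(y_0-y)\ge0$, and there is $\beta>0$ such that $y^*(y_0-y)<\beta$ implies $|y_0-y|\le\alpha$. Hence $|y_0-y|\le\alpha+2\beta^{-1}y^*(y_0-y)$. Apply this to $y=Me/\|e\|_X$.
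\end{proof}

The next fact is well known; see \cite{F}.

\begin{lemma}\label{l:fitz}
Let $u$ be real-valued and $1$-Lipschitz near $x$ for the Euclidean distance. If $\partial_eu(x)=1$ for a unit vector $e$, then $u$ is differentiable at $x$.
\end{lemma}

\begin{proof}
Assume $x=0$ and $u(0)=0$. Fix $\eps>0$ and put $t=|h|/\eps$. Then
\[
u(h)\le u(-te)+|h+te|\le\langle h,e\rangle+\eps|h|/2+o(|h|).
\]
The lower bound follows by considering $-u(-\,\cdot)$.
\end{proof}

\section{The main results}\label{s:main}

The full form of Theorem \ref{t:A} is the following. The last sentence of Theorem \ref{t:A} then follows from Corollary \ref{c:ends}.

\begin{theorem}\label{t:main}
Let $1\le k\le n$, $m\ge1$, $d:=\min\{k,m\}-1$ and $E\subseteq(0,1)^n$. Let $S$ be the set of maps in $\lip(Q,\R^m)$ which are differentiable along no $k$-plane at any point of $E$. The following are equivalent:
\begin{itemize}
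\item[(i)] $E$ is covered by countably many closed sets with a $d$-dimensional tangent field;
\item[(ii)] $S$ is residual;
\item[(iii)] $S$ is residual in some non-empty open subset of $\lip(Q,\R^m)$.
\end{itemize}
If $E$ is analytic and these conditions fail, then $S$ is meagre.
\end{theorem}

\begin{theorem}\label{t:norms}
For $k=1$ and $d=0$, Theorem \ref{t:main} holds for any norm on $\R^n$, and with $\R^m$ replaced by any non-zero separable Banach space whose closed unit ball has a strongly exposed point.
\end{theorem}

This covers all finite-dimensional targets, and all separable ones with the Radon--Nikod\'ym property. Our results rest on the following three propositions.

\begin{proposition}\label{p:rough}
Let $d<\min\{n,m\}$, and let $K\subseteq(0,1)^n$ be a compact set with a $d$-dimensional tangent field. The typical $f\in\lip(Q,\R^m)$ is differentiable along no $(d+1)$-plane at any point of $K$.
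\end{proposition}

\begin{proposition}\label{p:point}
Let $X,Y$ be as in Subsection \ref{ss:norms}, and let $1\le k\le n$. Suppose that $E\subseteq(0,1)^n$ is not covered by countably many compact sets with a $(k-1)$-dimensional tangent field. Let $\mathcal R$ be residual in a non-empty open subset of $\lip(Q,Y)$. Then there are $x\in E$ and $\fe\in O(k,n)$ such that, for every $\fe$-extremal $L$, some $f\in\mathcal R$ satisfies
\[
f(x+\fe z)=f(x)+L\fe z+o(|z|),\qquad z\in\R^k.
\]
\end{proposition}

\begin{proposition}\label{p:zah}
Let $N\subseteq\R^n$ be a null $G_\delta$ set. There is a $1$-Lipschitz map $f:\R^n\to\R^n$ with $|f|\le1$ which is differentiable at every point outside $N$, and such that for every $x\in N$ and every linear $L$,
\begin{equation}\label{e:nondiff}
\limsup_{y\to x}\frac{|f(y)-f(x)-L(y-x)|}{|y-x|}\ge c_n:=\frac1{64n^2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
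If (i) holds, we may take the covering sets to be compact subsets of $(0,1)^n$. Since $k\ge d+1$, Proposition \ref{p:rough} gives (ii). Clearly (ii) implies (iii).

Suppose that (iii) holds and (i) fails. Apply Proposition \ref{p:point} with $\mathcal R=S$ and with $d+1$ in place of $k$. Let $L$ be $\fe^T$ followed by the inclusion $\R^{d+1}\subseteq\R^m$. It is $\fe$-extremal by Lemma \ref{l:extremal}(a). We obtain $f\in S$ which is differentiable at $x\in E$ along a $(d+1)$-plane. If $k\le m$, this contradicts $f\in S$.

If $k>m$, then $d+1=m$, and the $l$-th component of $f$ has derivative $1$ at $x$ along the $l$-th column of $\fe$. By Lemma \ref{l:fitz}, $f$ is differentiable at $x$. This is again a contradiction.

Finally, let $E$ be analytic. The quadruples $(f,x,\fe,A)$ with $f(x+\fe z)=f(x)+Az+o(|z|)$ form a Borel subset of a Polish space. Restricting to $x\in E$ and projecting, we see that the complement of $S$ is analytic. So $S$ has the Baire property \cite[Theorem 21.6]{K}. Hence either $S$ is meagre or (iii) holds.
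\end{proof}

\begin{proof}[Proof of Theorem \ref{t:norms}]
Let $F\subseteq(0,1)^n$ be $F_\sigma$ and purely unrectifiable. By \cite[Theorem 1.2]{DM2}, the typical $f$ satisfies
\[
\liminf_{r\to0}\ r^{-1}\sup_{\|h\|_X\le r}|f(x+h)-f(x)-Lh|=0\qquad\text{for all }x\in F,\ L\in\cK.
\]
This rules out directional derivatives on $F$ and gives (i)$\Rightarrow$(ii). The rest is proved as above, with Lemma \ref{l:extremal}(b) in place of (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
A Lipschitz map $f$ is differentiable exactly on the set
\[
\bigcap_j\bigcup_L\bigcup_i\big\{x:|f(x+h)-f(x)-Lh|\le|h|/j\text{ whenever }|h|<1/i\big\},
\]
where $L$ runs over the rational matrices. Its complement is $G_{\delta\sigma}$, and it is null by Rademacher's theorem.

Conversely, let $E=\bigcup_{i\ge1}N_i$ with each $N_i$ a null $G_\delta$ set. It suffices to treat $m=n$. As on the line \cite{Z,FP}, we take a weighted sum. Let $f_i$ be given by Proposition \ref{p:zah} for $N_i$, and put $f:=\sum_i\eta^if_i$ with $\eta:=c_n/4$. The part of the series after the $i$-th term has Lipschitz constant at most $c_n\eta^i/2$.

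If $x\notin E$, every term is differentiable at $x$, and hence so is $f$. If $x\in E$, let $i$ be the least index with $x\in N_i$. The earlier terms are differentiable at $x$, so \eqref{e:nondiff} holds for $f$ with the constant $c_n\eta^i/2$.
\end{proof}

\begin{remark}
For $k\ge2$ the Euclidean norms in Theorem \ref{t:main} cannot be replaced by arbitrary ones. Take $X$ Euclidean, $Y=\ell_\infty^m$ and $y_0=(1,\dots,1)$. Proposition \ref{p:point} with $k=1$, Lemmas \ref{l:extremal}(b) and \ref{l:fitz}, and the Baire property show that the typical map has a point of differentiability on any given segment. For the Euclidean target and $n,m\ge2$, it has none.
\end{remark}

\section{Roughing smooth maps on sets with a tangent field}\label{s:rough}

In this section both norms are Euclidean. We measure non-differentiability by
\[
\Delta f(x,w):=\frac{|f(x+2w)-2f(x+w)+f(x)|}{|w|}.
\]

\begin{proof}[Proof of Proposition \ref{p:rough}]
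Put $c:=2^{-n}/(10n)$. Fix a $(d+1)$-plane $W$ and $j\in\N$. For compact $C\subseteq K$, let $\cO(C)$ be the set of continuous $f:Q\to\R^m$ such that every $x\in C$ admits $w\in W$ with
\[
0<|w|<1/j,\qquad x+2w\in(0,1)^n,\qquad\Delta f(x,w)>c.
\]
The same $w$ works for all nearby pairs $(f,x)$. By compactness, $\cO(C)$ is open in the supremum norm.

It suffices to show that $\cO(K)\cap\lip(Q,\R^m)$ is dense. Indeed, let $j$ range over $\N$ and $W$ over a countable dense set of planes. The typical $f$ then satisfies $\limsup_{W\ni w\to0}\Delta f(x,w)\ge c$ for all these $W$ and all $x\in K$. This extends to every $(d+1)$-plane, because $|\Delta f(x,w)-\Delta f(x,w')|\le4|w-w'|/|w|$ when $|w|=|w'|$. Differentiability along $W$ would make the upper limit zero.

Fix $g\in\cS$. We approximate it in two steps.

\smallskip
\emph{Step 1: making room.} Take $\varphi$ from Proposition \ref{p:tf}(c) and put $g_0:=g-Dg\,\varphi$. At each point, $Dg_0$ is within $C_g\eps$ of $Dg\,(I-P)$ for some $P\in\cP$, where $C_g$ depends only on $g$. On $K$ we may take $\tr(I-P)\le d$. Then the $(d+1)$-th largest eigenvalue of $I-P$ is at most $d/(d+1)\le1-1/n$.

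So, for small $\eps$, the map $g_0$ lies in $\cS$ and is as close to $g$ as we wish. Moreover, on $K$ the $(d+1)$-th singular value of $Dg_0$ is at most $1-1/(2n)$. Fix $0<\eta<1/(4n)$ with $\|Dg_0\|\le1-\eta$ on $Q$.

\smallskip
\emph{Step 2: oscillating.} Take a smooth, locally finite partition of unity on $\R^n$ such that each point lies in at most $2^n$ supports, and $Dg_0$ oscillates by at most $\eta/4$ on the part of each support in $Q$. Let $\theta_1,\dots,\theta_p$ be the members whose supports meet $K$, and pick $x_i\in K\cap\spt\theta_i$. The compact sets $K_i:=K\cap\{\theta_i\ge2^{-n}\}$ cover $K$.

Let $V\subseteq\R^n$ and $V'\subseteq\R^m$ be spanned by the first $d$ right and left singular vectors of $Dg_0(x_i)$. Since $\dim W>d$ and $m>d$, there are unit vectors $e_i\in W\cap V^\perp$ and $\nu_i\in(V')^\perp$. The map $Dg_0(x_i)+s\,\nu_i\otimes e_i$ sends $V$ into $V'$ and $V^\perp$ into $(V')^\perp$. Hence
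\begin{equation}\label{e:room}
\|Dg_0(x_i)+s\,\nu_i\otimes e_i\|\le\max\Big\{1-\eta,\ 1-\frac1{2n}+|s|\Big\}=1-\eta\qquad\text{for }|s|\le\frac1{4n}.
\end{equation}
For small $r_1,\dots,r_p>0$ define
\[
g_i(y):=g_{i-1}(y)+\frac{r_i}{4n}\,\theta_i(y)\sin\Big(\frac{\langle e_i,y\rangle}{r_i}\Big)\nu_i.
\]
Up to an error of at most $\sum_ir_i\|\nabla\theta_i\|_\infty$, the derivative $Dg_p(y)$ equals
\[
\Big(1-\sum_i\theta_i(y)\Big)Dg_0(y)+\sum_i\theta_i(y)\big(Dg_0(y)+s_i\,\nu_i\otimes e_i\big)
\]
for some $|s_i|\le1/(4n)$. By \eqref{e:room}, this has norm at most $1-3\eta/4$. So if all $r_i$ are small, $g_p$ lies in $\cS$ and is close to $g_0$.

Let $x\in K_i$. Choose $h\in[\pi/2,3\pi/2]$ with $|\sin(\langle e_i,x\rangle/r_i+h)|=1$, and put $w:=hr_ie_i$. Since $g_{i-1}$ and $\theta_i$ are smooth,
\[
\Delta g_i(x,w)\ge\frac{\theta_i(x)}{4n}\cdot\frac{4\sin^2(h/2)}h-O(r_i)\ge\frac{2^{-n}}{3\pi n}-O(r_i),
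\]
uniformly in $x$. As $3\pi<10$, we get $g_i\in\cO(K_i)$ for small $r_i$. We choose $r_1,r_2,\dots$ in this order, each so small that $g_i$ also stays in the open sets $\cO(K_l)$, $l<i$. Then $g_p\in\cO(K)$.
\end{proof}

\section{Construction of a point of differentiability}\label{s:point}

We prove Proposition \ref{p:point}, in the setting of Subsection \ref{ss:norms}. Replacing $E$ by a subset which still satisfies the hypothesis, we assume $E\subseteq Q':=[2s,1-2s]^n$ for some $s>0$. For $F:Q\to Y$, $y\in Q'$ and $\fe\in O(k,n)$ put
\[
[F]_{y,\fe}:=\sup_{0<|z|\le s}\frac{|F(y+\fe z)-F(y)|}{|z|}.
\]
If $F$ is smooth, this is continuous in $y$ and at least $\|DF(y)\fe\|$. If $F$ is $2$-Lipschitz, it is $2$-Lipschitz in $\fe$.

The next definition follows the description of tangent spaces to measures by duality \cite{BCJ,AM}.

\begin{definition}
A bounded Borel vector field $\xi$ is \emph{tangent} to a compactly supported probability measure $\mu$ if $\int\langle\nabla u_i,\xi\rangle\,d\mu\to0$ for every sequence of smooth real functions $u_i$, defined on a common neighbourhood of $\spt\mu$, which tend to $0$ uniformly and have uniformly bounded gradients.

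A compact set $Z$ is \emph{$\fe$-thin} if the following is impossible for some $\delta>0$: there are a probability measure $\mu$ on $Z$ and a field $\xi$ of $n\times k$ matrices, with columns tangent to $\mu$, such that $\|\xi-\fe\|\le\delta$ $\mu$-a.e.
\end{definition}

Compact subsets of $\fe$-thin sets are $\fe$-thin. For fixed $Z$, the set of $\fe$ for which $Z$ is $\fe$-thin is open.

\begin{lemma}\label{l:thin}
If $Z$ is $\fe$-thin for every $\fe\in O(k,n)$, then $Z$ has a $(k-1)$-dimensional tangent field.
\end{lemma}

\begin{proof}
Otherwise Proposition \ref{p:tf} gives a normal $T=\theta|T|$ and a Borel set $A\subseteq Z$, with $|T|(A)>0$, on which $\operatorname{rank}\theta\ge k$. Let $\theta_l$ be the rows of $\theta$. If the $u_i$ are as in the definition, on an open set $\Omega$, then
\begin{equation}\label{e:weak}
\int_\Omega b\,\langle\nabla u_i,\theta_l\rangle\,d|T|\to0.
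\end{equation}
For $b\in C_c^\infty(\Omega)$ this follows by integrating by parts. By density it holds for all $b\in L^1(|T|)$.

The Gram--Schmidt process gives a Borel map $\xi:A\to O(k,n)$ whose columns are combinations of the $\theta_l$ with Borel coefficients. Shrinking $A$, we may assume that the coefficients are bounded. Choose $\fe$ in the support of the image under $\xi$ of the restriction of $|T|$ to $A$. For $\delta>0$, let $\mu$ be the normalised restriction of $|T|$ to $A\cap\{\|\xi-\fe\|\le\delta\}$. By \eqref{e:weak}, the columns of $\xi$ are tangent to $\mu$. So $Z$ is not $\fe$-thin.
\end{proof}

The main estimate says that a nearly extremal derivative is stable outside a thin set.

\begin{lemma}\label{l:stable}
Let $L$ be $\fe$-extremal and let $\lambda>0$. There is $\delta\in(0,\lambda]$ with the following property. Suppose that $g,h_i\in\cS$, that $h_i\to g$ uniformly, and that $Z\subseteq Q'$ is compact with
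\[
\|Dg(y)-L\|\le\delta,\qquad[h_i-g]_{y,\fe}\ge\lambda\qquad\text{for all }y\in Z\text{ and all }i.
\]
Then $Z$ is $\fe$-thin.
\end{lemma}

\begin{proof}
Fix a $\lambda/8$-net of the unit sphere of $\R^k$, with $q$ elements. Put $\alpha:=\lambda/(13q)$, take $\ell$ from \eqref{e:extremal}, and let $\delta:=\alpha/(1+3\|\ell\|)$. Suppose that $\mu$ and $\xi$ exist as in the definition of thinness, for this $\delta$. Write $F_i:=h_i-g$. These maps are $2$-Lipschitz and tend to $0$ uniformly.

Apply \eqref{e:extremal} with $M=Dh_i$, and use
\[
(L-Dh_i)\fe=(L-Dg)\fe+DF_i(\xi-\fe)-DF_i\,\xi.
\]
This gives $\|DF_i\fe\|\le2\alpha-\ell(DF_i\,\xi)$ $\mu$-a.e. We have $\ell(DF_i\,\xi)=\sum_l\langle\nabla(y_l^*\circ F_i),\xi_l\rangle$ for some fixed $y_l^*\in Y^*$, where $\xi_l$ are the columns of $\xi$. Therefore
\begin{equation}\label{e:L1}
\limsup_i\int\|DF_i\fe\|\,d\mu\le2\alpha.
\end{equation}

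We now use a version of Riesz's rising sun argument. Let $z$ belong to the net and put $v:=\fe z$. On $(s,1-s)^n$ define
\[
u_i(y):=\max_{0\le t\le s}\big(|F_i(y+tv)-F_i(y)|-\lambda t/2\big),\qquad G_i^z:=\{u_i>0\}.
\]
The $u_i$ are non-negative and $4$-Lipschitz, and they tend to $0$ uniformly. If $y\in G_i^z$, the maximum is attained at some $t>0$. For small $\tau>0$, using $t-\tau$ at the point $y+\tau v$ gives
\[
u_i(y+\tau v)\ge u_i(y)+\lambda\tau/2-|F_i(y+\tau v)-F_i(y)|.
\]
Outside $G_i^z$ the function $u_i$ attains its minimum, so its gradient vanishes there wherever it exists. Hence
\[
\partial_vu_i\ge\tfrac\lambda2\mathbf 1_{G_i^z}-\|DF_i\fe\|\qquad\Leb\text{-a.e.}
\]
The right side is bounded and lower semicontinuous. By Fatou's lemma, a sufficiently fine mollification $\tilde u_i$ of $u_i$ satisfies
\[
\frac\lambda2\mu(G_i^z)-\int\|DF_i\fe\|\,d\mu-\frac1i\le\int\partial_v\tilde u_i\,d\mu\le\int\langle\nabla\tilde u_i,\xi z\rangle\,d\mu+4\delta.
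\]
The last integral tends to $0$. By \eqref{e:L1} and $\delta\le\alpha$, we get $\limsup_i\mu(G_i^z)\le12\alpha/\lambda$.

On the other hand, for each $i$ the $q$ sets $G_i^z$ cover $Z$. Indeed, for $y\in Z$ there are $0<t\le s$ and a unit vector $z'$ with $|F_i(y+t\fe z')-F_i(y)|>3\lambda t/4$. Replacing $z'$ by a nearest point of the net changes the left side by at most $\lambda t/4$. Hence $1\le12q\alpha/\lambda=12/13$, a contradiction.
\end{proof}

We also need to correct the derivative at one point while controlling all scales. A similar interpolation is used in \cite{DM2}.

\begin{lemma}\label{l:steer}
Let $h\in\cS$, $x\in Q'$, $L\in\cK$, $\fe\in O(k,n)$ and $0<\beta<1$. There is $g\in\cD$ with
\[
\|g-h\|_\infty<\beta,\qquad\|Dg(x)-L\|<\beta,\qquad[g-h]_{x,\fe}<\|(L-Dh(x))\fe\|+\beta.
\]
\end{lemma}

\begin{proof}
These conditions are open in the $C^1$ norm, so it suffices to find $g\in\cS$. Put $L':=(1-\beta/2)L$ and $A:=L'-Dh(x)$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=1$ on $(-\infty,-2]$, $\chi=0$ on $[0,\infty)$ and $|\chi'|\le1$. Define
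\[
g(y):=h(y)+\chi\Big(\kappa\log\frac{|y-x|}\kappa\Big)A(y-x).
\]
The three inequalities hold for small $\kappa$. Outside $B_\kappa(x)$ we have $g=h$. Inside, the distance from $Dg$ to the segment $[Dh(x),L']$ tends to $0$ uniformly as $\kappa\to0$. This segment is a compact subset of $\operatorname{int}\cK$, so $g\in\cS$ for small $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:point}]
There are a non-empty open set $\cU_1$ and dense open subsets $\cO_j$ of $\cU_1$ with $\bigcap_j\cO_j\subseteq\mathcal R$. Put $\lambda_j:=2^{-j}$.

\smallskip
\emph{Choice of the point and of the plane.} For each $g\in\cD\cap\cU_1$ and each $j$, fix a sequence $h_i^{g,j}\in\cD\cap\cO_j$ converging uniformly to $g$. Consider the compact sets
\[
Z(g,j,\fe',C,p):=\big\{y\in C\cap Q':[h_i^{g,j}-g]_{y,\fe'}\ge2\lambda_j\text{ for all }i\ge p\big\}.
\]
Here $p\in\N$, $C$ is a closed ball with rational centre and radius, and $\fe'$ belongs to a fixed countable dense subset of $O(k,n)$. Let $\mathcal Z$ be the countable family of finite intersections of these sets.

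By hypothesis, some $x\in E$ lies in no member of $\mathcal Z$ which has a $(k-1)$-dimensional tangent field. There is then $\fe\in O(k,n)$ such that
\begin{equation}\label{e:free}
\text{no $\fe$-thin member of $\mathcal Z$ contains $x$.}
\end{equation}
Otherwise, by compactness of $O(k,n)$, there would be finitely many members containing $x$ whose intersection is $\fe$-thin for every $\fe$. This would contradict Lemma \ref{l:thin}.

\smallskip
\emph{Construction of the map.} Let $L$ be $\fe$-extremal, and let $\delta_j$ be given by Lemma \ref{l:stable} for $\lambda_j$. We construct open sets $\cU_j$ and maps $g_j\in\cD\cap\cU_j$ such that $\overline{\cU_{j+1}}\subseteq\cU_j\cap\cO_j$, $\operatorname{diam}\cU_{j+1}\le\lambda_j$, and
\begin{equation}\label{e:ind}
\|Dg_j(x)-L\|<\delta_j,\qquad[g_{j+1}-g_j]_{x,\fe}\le8\lambda_j.
\end{equation}
Lemma \ref{l:steer} provides $g_1$.

Given $g_j$ and $\cU_j$, choose $C\ni x$ with $\|Dg_j-L\|\le\delta_j$ on $C\cap Q'$, and choose $\fe'$ with $\|\fe'-\fe\|\le\lambda_j/2$. By Lemma \ref{l:stable}, the set $Z(g_j,j,\fe',C,p)$ is $\fe$-thin for every $p$. By \eqref{e:free}, none of these sets contains $x$. So there is $h=h_i^{g_j,j}$, with $i$ large, such that
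\[
h\in\cU_j\cap\cO_j,\qquad[h-g_j]_{x,\fe}\le3\lambda_j.
\]
In particular $\|(L-Dh(x))\fe\|\le4\lambda_j$. Let $\cU_{j+1}$ be a sufficiently small ball centred at $h$. Lemma \ref{l:steer} gives $g_{j+1}\in\cD\cap\cU_{j+1}$ with $\|Dg_{j+1}(x)-L\|<\delta_{j+1}$ and $[g_{j+1}-h]_{x,\fe}\le5\lambda_j$. This completes the induction.

The $g_j$ converge uniformly to some $f\in\bigcap_j\cO_j\subseteq\mathcal R$. By \eqref{e:ind}, $[f-g_j]_{x,\fe}\le16\lambda_j$. Therefore
\[
\limsup_{z\to0}\frac{|f(x+\fe z)-f(x)-L\fe z|}{|z|}\le17\lambda_j
\]
for every $j$, which proves the proposition.
\end{proof}

\section{Construction of a map with a prescribed non-differentiability set}\label{s:zah}

We strengthen Lemma \ref{l:transport} in three steps and then prove Proposition \ref{p:zah}. For $\varphi:\R^n\to\R^n$ put
\[
\slope(\varphi,x):=\sup_{y\ne x}\frac{|\varphi(y)-\varphi(x)|}{|y-x|}.
\]
This is continuous in $x$ when $\varphi$ is smooth and Lipschitz.

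The first step makes the divergence at a point control the slopes at all scales. The iteration is modelled on Rubio de Francia's construction of $A_1$ weights.

\begin{lemma}\label{l:A1}
For all $R,\eps>0$ there is $\delta(R,\eps)>0$ with the following property. For every compact $K$ with $\Leb(K)<\delta(R,\eps)$ there is a smooth $\varphi:\R^n\to\R^n$ with $|\varphi|\le\eps$ and $D\varphi\in\cP$ everywhere, $\dv\varphi\ge1/4$ on $K$, and
\[
\slope(\varphi,x)\le16\dv\varphi(x)+\eps\qquad\text{for }x\in\overline{B_R}.
\]
\end{lemma}

\begin{proof}
First let $\sigma$ be smooth, with $D\sigma\in\cP$ and $\|\sigma\|_\infty\le\eta/8$. We claim that
\begin{equation}\label{e:max}
\Leb\big(\{x\in\overline{B_R}:\slope(\sigma,x)\ge\eta\}\big)\le C(n,R)\,\eta^{-n-1}\|\sigma\|_\infty.
\end{equation}
For $x$ in this set there is $y\ne x$ with $|\sigma(y)-\sigma(x)|\ge\eta|y-x|/2$, and necessarily $|y-x|\le1/2$. By Morrey's inequality, the mean of $\|D\sigma\|^{n+1}$ over $B_{2|y-x|}(x)$ is at least $c(n)\eta^{n+1}$. Moreover $\|D\sigma\|^{n+1}\le\dv\sigma$, and $\int_{B_{R+1}}\dv\sigma\le C(n,R)\|\sigma\|_\infty$ by the divergence theorem. The weak $(1,1)$ maximal inequality gives \eqref{e:max}.

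Fix $p\ge2$ with $2^{2-p}\le\eps$, and let $K_1:=K$ have measure less than $\delta$. For $l=1,\dots,p$, let $\varphi_l$ be given by Lemma \ref{l:transport} for $K_l$, with $t=1/2$ and $\Leb(B_r)=\Leb(K_l)+\delta$. Put
\[
\sigma_l:=\sum_{i\le l}2^{-i}\varphi_i,\qquad K_{l+1}:=\{x\in\overline{B_R}:\slope(\sigma_l,x)\ge2^{-l}\}.
\]
Then $D\sigma_l\in\cP$. By \eqref{e:max} and induction on $l\le p$, both $\Leb(K_l)$ and $\|\varphi_l\|_\infty$ tend to $0$ with $\delta$, uniformly in $K$. So for small $\delta$ the map $\varphi:=\sigma_p$ satisfies $|\varphi|\le\eps$. Also $\dv\varphi\ge2^{-l-1}$ on $K_l$ for $l\le p$.

Let $x\in\overline{B_R}$. Suppose that $x\in K_{l+1}$ for some $1\le l<p$, and take the least such $l$. With $\sigma_0:=0$, we have $\slope(\sigma_{l-1},x)\le2^{1-l}$. Since each $\varphi_i$ is $1$-Lipschitz,
\[
\slope(\varphi,x)\le2^{1-l}+\sum_{i\ge l}2^{-i}\le2^{2-l}\le16\dv\varphi(x).
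\]
If there is no such $l$, then $x\notin K_p$, and $\slope(\varphi,x)\le2^{1-p}+2^{-p}\le\eps$.
\end{proof}

The second step passes from compact sets to null sets, at the cost of replacing smoothness by differentiability. We split a cover into even and odd blocks, a device familiar from \cite{Ba}.

\begin{lemma}\label{l:null}
Let $N\subseteq\R^n$ be null and let $R,\eps>0$. There is an everywhere differentiable $\psi:B_R\to\R^n$ with $|\psi|\le\eps$ and $\dist(D\psi,\cP)\le\eps$ on $B_R$, and $\dist(D\psi,\cP(\frac1{8n}))\le\eps$ on an open set containing $N\cap B_R$.
\end{lemma}

\begin{proof}
We construct smooth maps $\varphi_i$ with $D\varphi_i\in\cP$. They determine smooth weights $a_i:\R^n\to[0,1]$ and numbers $\eps_i,\delta_i$ through
\[
a_1=a_2=1,\qquad a_{i+2}=a_i\Big(1-\frac{\dv\varphi_i}n\Big),\qquad
\eps_i=\frac{2^{-i}\eps}{1+\max_{\overline{B_R}}|\nabla a_i|},\qquad\delta_i=\delta(R,\eps_i).
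\]
Cover $N$ by a sequence of open balls $C_l$ with total volume less than $\min\{\delta_1,\delta_2\}$. Put $q_0=0$ and $q_1=1$. Once $q_i$ is known, let $K_i:=\bigcup_{q_{i-1}<l\le q_i}\overline{C_l}$, and take $\varphi_i$ from Lemma \ref{l:A1} for $K_i$ and $\eps_i$. This determines $\delta_{i+2}$. Choose $q_{i+1}>q_i$ with $\sum_{l>q_{i+1}}\Leb(C_l)<\delta_{i+2}$. This ensures $\Leb(K_{i+2})<\delta_{i+2}$, so the construction can continue.

Define
\[
\psi:=\frac1{2n}\sum_ia_i\varphi_i,\qquad P:=\frac1{2n}\sum_ia_iD\varphi_i.
\]
Clearly $|\psi|\le\eps$. The identity $a_i\dv\varphi_i=n(a_i-a_{i+2})$ telescopes and gives $\sum_ia_i\dv\varphi_i\le2n$. So the series for $P$ converges everywhere to a positive semidefinite matrix with trace at most $1$. In particular $P\in\cP$. On $K_i$, summing over the indices up to $i$ with the parity of $i$ gives
\[
2n\tr P\ge n(1-a_{i+2})\ge\dv\varphi_i\ge1/4.
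\]
Thus $P\in\cP(\frac1{8n})$ on $\bigcup_lC_l$.

For $x,y\in B_R$, Lemma \ref{l:A1} gives
\begin{align*}
|a_i(y)\varphi_i(y)-a_i(x)\varphi_i(x)|&\le a_i(x)|\varphi_i(y)-\varphi_i(x)|+\eps_i|a_i(y)-a_i(x)|\\
&\le\big(16a_i(x)\dv\varphi_i(x)+2^{-i}\eps\big)|y-x|.
\end{align*}
For each fixed $x$ the coefficients are summable. By dominated convergence, $\psi$ is differentiable at $x$, term by term. Finally $\|D\psi-P\|\le\sum_i\eps_i|\nabla a_i|\le\eps$.
\end{proof}

The third step localises the map and makes it smooth near the null set.

\begin{lemma}\label{l:local}
Let $N$ be a null subset of an open set $U\subseteq\R^n$, let $\omega:U\to(0,\infty)$ be continuous, and let $\eps>0$. There are an open set $U'$, with $N\subseteq U'\subseteq U$, and an everywhere differentiable $\psi:U\to\R^n$ such that:
\begin{itemize}
\item[(a)] $|\psi|\le\omega$ and $\dist(D\psi,\cP)\le\eps$ on $U$;
\item[(b)] on $U'$, the map $\psi$ is smooth and $\dist(D\psi,\cP(\frac1{8n}))\le\eps$.
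\end{itemize}
\end{lemma}

\begin{proof}
Let $(\theta_i)_{i\ge1}$ be a smooth, locally finite partition of unity on $U$ with compact supports. Choose $\eps_i>0$ with
\[
2\eps_i\le\min_{\spt\theta_i}\omega,\qquad\eps_i(1+\|\nabla\theta_i\|_\infty)\le2^{-i-1}\eps.
\]
Apply Lemma \ref{l:null} with $\eps_i$, on a ball containing $\spt\theta_i$. We obtain a map $\psi_i$ and an open set $U_i\supseteq N\cap\spt\theta_i$. Put
\[
\psi^0:=\sum_i\theta_i\psi_i,\qquad U':=U\setminus\bigcup_i(\spt\theta_i\setminus U_i).
\]
The set $U'$ contains $N$, and it is open by local finiteness. We have $D\psi^0=\sum_i\theta_iD\psi_i+\sum_i\psi_i\otimes\nabla\theta_i$. By convexity, $\psi^0$ satisfies all the inequalities in (a) and (b) with $\omega/2$ and $\eps/2$. In particular it is locally Lipschitz.

Now let $(\zeta_i)_{i\ge1}$ be a partition of unity of the same kind on $U'$. Let $\psi^i$ be a mollification of $\psi^0|_{U'}$, defined near $\spt\zeta_i$ and so fine that on $\spt\zeta_i$
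\[
|\psi^i-\psi^0|\le\min\Big\{\frac\omega2,\ \dist(\cdot,\R^n\setminus U')^2,\ \frac{2^{-i-1}\eps}{1+\|\nabla\zeta_i\|_\infty}\Big\}.
\]
Put $\psi:=\sum_i\zeta_i\psi^i$ on $U'$, and $\psi:=\psi^0$ on $U\setminus U'$. On $U'$ the map $\psi$ is smooth, and
\[
D\psi=\sum_i\zeta_iD\psi^i+\sum_i(\psi^i-\psi^0)\otimes\nabla\zeta_i.
\]
Convexity gives (b). At $x\in U\setminus U'$ we have $|\psi(y)-\psi^0(y)|\le|y-x|^2$ for all $y\in U$. So $\psi$ is differentiable at $x$ with derivative $D\psi^0(x)$, and (a) follows.
\end{proof}

The iteration is driven by the following algebraic fact. For an $n\times n$ matrix $L$ with $\|L\|\le1$ and for $O\in O(n,n)$, put
\[
a(L,O):=L+(I-LL^T)O.
\]
Note that $\|a(L,O)\|\le2$ and
\begin{equation}\label{e:alip}
\|a(L,O)-a(L',O')\|\le3\|L-L'\|+\|O-O'\|.
\end{equation}

\begin{lemma}\label{l:algebra}
Let $\|L\|\le1$.
\begin{itemize}
\item[(a)] $\|L-a(L,O)P\|\le1$ for all $O\in O(n,n)$ and all $P\in\cP$.
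\item[(b)] There is $O\in O(n,n)$ such that $|a(L,O)v|\ge|v|$ for all $v\in\R^n$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $H:=-(I-LL^T)O$. Then
\[
L-a(L,O)P=\begin{pmatrix}L&H\end{pmatrix}\begin{pmatrix}I-P\\P\end{pmatrix}.
\]
Both factors have norm at most $1$, since $LL^T+HH^T=LL^T+(I-LL^T)^2\le I$ and $(I-P)^2+P^2\le I$.

(b) Take a polar decomposition $L=SO$, with $S\in\cP$. Then $a(L,O)=(I+S-S^2)O$, and $I+S-S^2\ge I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:zah}]
Write $N=\bigcap_{j\ge1}G_j$ with $G_j$ open. Let $(O_j)$ be a sequence in $O(n,n)$ which has every element of $O(n,n)$ as a cluster point. Put $\lambda_j:=1-2^{-j}$.

\smallskip
\emph{Construction of the map.} We construct decreasing open sets $U_j$, with $N\subseteq U_j\subseteq G_j$, and everywhere differentiable maps $f_j:\R^n\to\R^n$ which are smooth on $U_j$ and satisfy $\|Df_j\|\le\lambda_j$. Start with $U_1=G_1$ and $f_1=0$.

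Suppose that $U_j$ and $f_j$ are given. For $x\in U_j$, let $r_j(x)$ be the largest $r\le2^{-j}$ such that $B_r(x)\subseteq U_j$ and $Df_j$ oscillates by at most $2^{-j}$ on $B_r(x)$. Put $r_j=0$ off $U_j$. The function $r_j$ is $1$-Lipschitz, and it is positive on $U_j$. On $U_j$ define
\[
A_j:=\lambda_j\,a(Df_j/\lambda_j,O_j),\qquad
\omega_j:=2^{-j-2}\min\Big\{r_1^2,\dots,r_j^2,\ \frac1{1+\max_{|v|=1}\|\partial_vA_j\|}\Big\}.
\]
Apply Lemma \ref{l:local} with $U_j$, $\omega_j$ and $\eps=2^{-j-3}$, to obtain $U_j'$ and $\psi_j$. Put $U_{j+1}:=U_j'\cap G_{j+1}$ and
\[
f_{j+1}:=f_j-A_j\psi_j\quad\text{on }U_j,\qquad f_{j+1}:=f_j\quad\text{off }U_j.
\]
Then $f_{j+1}$ is smooth on $U_{j+1}$, and
\begin{equation}\label{e:small}
|f_{j+1}-f_j|\le2^{-j-1}r_i^2\qquad\text{on }\R^n\text{, for all }i\le j.
\end{equation}
If $x\notin U_j$, then $r_j(y)\le|y-x|$. So $f_{j+1}$ is differentiable at $x$ with derivative $Df_j(x)$. If $x\in U_j$, the product rule gives a matrix $P_j(x)\in\cP$ such that
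\begin{equation}\label{e:rec}
\big\|Df_{j+1}(x)-\big(Df_j(x)-A_j(x)P_j(x)\big)\big\|\le2\cdot2^{-j-3}+2^{-j-2}=2^{-j-1}.
\end{equation}
For $x\in N$ we may take $P_j(x)\in\cP(\frac1{8n})$, so that $\|P_j(x)\|\ge1/(8n^2)$. By Lemma \ref{l:algebra}(a) and \eqref{e:rec}, $\|Df_{j+1}\|\le\lambda_j+2^{-j-1}=\lambda_{j+1}$. This completes the induction.

By \eqref{e:small}, the $f_j$ converge uniformly to a $1$-Lipschitz map $f$ with
\begin{equation}\label{e:tail}
|f-f_j|\le r_j^2\qquad\text{for every }j.
\end{equation}
In particular $|f|\le1$.

\smallskip
\emph{Differentiability outside $N$.} If $x\notin N$, then $x\notin U_j$ for some $j$. By \eqref{e:tail}, $|f(y)-f_j(y)|\le|y-x|^2$ for all $y$. So $f$ is differentiable at $x$.

\smallskip
\emph{Non-differentiability on $N$.} Let $x\in N$, let $L$ be linear, and let $\beta$ be the upper limit in \eqref{e:nondiff}. Put $L_j:=Df_j(x)$. Let $|y-x|=r:=r_j(x)$. Then $r_j(y)\le2r$, so the definition of $r_j$ and \eqref{e:tail} give
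\[
|f(y)-f(x)-L_j(y-x)|\le2^{-j}r+5r^2\le6\cdot2^{-j}r.
\]
Hence $\limsup_j\|L_j-L\|\le\beta$. If $L_*$ is a cluster point of $(L_j)$, it follows that $\|L_*\|\le1$ and
\[
\limsup_j\|L_j-L_*\|\le2\beta,\qquad\limsup_j\|L_{j+1}-L_j\|\le2\beta.
\]
Take $O$ from Lemma \ref{l:algebra}(b) for $L_*$, and restrict to a sequence of indices along which $O_j\to O$. By \eqref{e:alip}, $\|A_j(x)-a(L_*,O)\|\le6\beta+o(1)$ along this sequence. Now \eqref{e:rec} yields
\[
2\beta+o(1)\ge\|A_j(x)P_j(x)\|\ge\|a(L_*,O)P_j(x)\|-6\beta-o(1)\ge\frac1{8n^2}-6\beta-o(1).
\]
Thus $\beta\ge1/(64n^2)$.
\end{proof}

\end{document}
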